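# Stationary states of classical Coulomb systems. Screening implies thermal equilibrium.

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the ergodic hypothesis for infinite classical Coulomb systems in the class of screened states. In dimension $d\ge2$, a translation invariant stationary state with exponentially decaying correlations and non degenerate current fluctuations is in thermal equilibrium. No noise, small parameter or a priori Gibbs structure is used. The proof extracts Ward Identities from the Coulomb singularity at complex wave vectors and combines them with the BBGKY hierarchy into a closed equation.

## 1. Main results

We study infinitely many classical particles in $\mathbb R^d$, $d\ge 2$, with formal Hamiltonian
$$H=\sum_a \tfrac12 m_{\alpha_a}|v_a|^2+\sum_{a<b}V_{\alpha_a\alpha_b}(x_a-x_b),\qquad V_{\alpha\beta}=q_\alpha q_\beta G+U_{\alpha\beta}.\tag{1.1}$$
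The index $\alpha$ runs over finitely many species, with masses $m_\alpha>0$ and charges $q_\alpha$ not all zero. The function $G$ is the Coulomb potential, $-\Delta G=\delta$, and the mean charge, if any, is compensated by a uniform background. The short range part $U_{\alpha\beta}=U_{\beta\alpha}$ is even, is $C^1$ away from the origin, and satisfies
$$|U_{\alpha\beta}(x)|+|\nabla U_{\alpha\beta}(x)|\le C|x|^{-\gamma}e^{-\mu_0|x|},\qquad 0\le\gamma<d,\quad \mu_0>0.\tag{1.2}$$
One species with $U=0$ is the *one-component plasma*. We write $z=(x,v,\alpha)$, and $\int dz$ includes the sum over species. The pair force is $F(z,z')=-\nabla V_{\alpha\alpha'}(x-x')$, with $F=0$ if $x=x'$.

A *state* is the law of a point process in the variable $z$, invariant under space translations, with correlation functions $\rho_n(z_1,\dots,z_n)$ and positive densities $\bar\rho_\alpha$. The truncated functions $u_n$ are defined by $\rho_n=\sum_\pi\prod_{B\in\pi}u_{|B|}(z_B)$, where $\pi$ runs over the partitions of $\{1,\dots,n\}$. The state is *screened* if for each $n\ge1$ there is $\mu_n>0$ such that, for all $l$,
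$$\int |u_n(z_1,\dots,z_n)|\prod_{i=1}^n(1+|v_i|)^l\,dv_i\le C_{n,l}\,e^{-\mu_n\operatorname{diam}\{x_1,\dots,x_n\}}.\tag{1.3}$$
No uniformity in $n$ is required. The state is *stationary* if it solves the BBGKY hierarchy in the sense of distributions:
$$\sum_{i=1}^n\Big[v_i\cdot\nabla_{x_i}\rho_n+\frac1{m_{\alpha_i}}\nabla_{v_i}\cdot(\mathcal F_i\rho)_n\Big]=0,\qquad n\ge1,\tag{1.4}$$
$$(\mathcal F_i\rho)_n=\sum_{j\ne i}F(z_i,z_j)\rho_n+\int F(z_i,z)\big[\rho_{n+1}(z_1,\dots,z_n,z)-\rho_n\,\rho_1(z)\big]dz.\tag{1.5}$$
The subtraction in (1.5) expresses neutrality and makes the integral absolutely convergent.

As is customary for Coulomb systems [GLM, M], an *equilibrium state* with temperature $T>0$ and mean velocity $w$ is a state such that
$$\rho_n=r_n\prod_{i=1}^nM_{\alpha_i}(v_i),\qquad M_\alpha(v)=\Big(\frac{m_\alpha}{2\pi T}\Big)^{d/2}e^{-m_\alpha|v-w|^2/2T},\tag{1.6}$$
where the $r_n$ depend only on positions and species and solve the Born–Green–Yvon equations
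$$T\nabla_{x_i}r_n=(\mathcal F_ir)_n.\tag{1.7}$$
Screened equilibrium states are stationary. An explicit example is the planar one-component plasma at $T=q^2/4\pi$, whose truncated functions have Gaussian decay [J]. In $d=3$, exponential clustering of equilibrium states in the Debye–Hückel regime was proved by Brydges and Federbush [BF] and by Imbrie [I].

We denote by $S(\xi)$ the Fourier transform of the covariance of the charge density. The *plasma frequency* $\omega$ and the *current covariance* $\Sigma$ are
$$\omega^2=\sum_\alpha\frac{\bar\rho_\alpha q_\alpha^2}{m_\alpha},\qquad \Sigma=\lim_{\Lambda\uparrow\mathbb R^d}\frac1{|\Lambda|}\operatorname{Cov}\Big(\sum_{x_a\in\Lambda}q_{\alpha_a}v_a\Big),\tag{1.8}$$
where $\Lambda$ is a ball. One has $\Sigma\neq0$ whenever the velocities, given the positions, are independent and not deterministic. In particular this holds at equilibrium.

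The *ergodic hypothesis* for infinite systems asserts that sufficiently regular translation invariant stationary states are mixtures of equilibrium states; see [S]. It is a central missing ingredient in the derivation of the Euler equations from Newton's laws. Olla, Varadhan and Yau [OVY], Fritz, Funaki and Lebowitz [FFL] and Liverani and Olla [LO] obtained it after adding a noise to the dynamics. Without noise, Gurevich and Suhov [GS] proved it for short range forces, among states assumed from the start to be Gibbs fields for some unknown many-body potential; see also [G]. Other results assume that the velocities are Maxwellian [GV, GeS], or that the state is stable under perturbations of the dynamics [AGGL].

For Coulomb forces, the consequences of screening *at equilibrium* are well known [GLM, BGLM, M]. Out of equilibrium, Velázquez and Winter [VW] studied the pair correlation of a non Maxwellian plasma within the first truncation of (1.4). We know of no earlier classification of the stationary states of the full Coulomb hierarchy. The following theorem gives one in the class of screened states, at any density and coupling.

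**Theorem 1.1.** *Consider a screened stationary state of (1.1), with $d\ge2$.*

1. *There is $T\ge0$ such that*
$$S(\xi)=T|\xi|^2+O(|\xi|^4),\qquad \Sigma=T\omega^2\,\mathbb 1.\tag{1.9}$$
2. *If $\Sigma\ne0$, there is $w\in\mathbb R^d$ such that, for all $n$ and all $i$ with $q_{\alpha_i}\ne0$, the function $\rho_n$ depends on $v_i$ only through the factor $M_{\alpha_i}(v_i)$.*
3. *If $\Sigma\ne0$ and all species are charged, then (1.6) and (1.7) hold, so the state is an equilibrium state.*

Under a standard bound on the correlation functions the conclusion takes the Dobrushin–Lanford–Ruelle form. It also extends to neutral species, however small the concentration of the charges.

**Theorem 1.2.** *Consider a screened stationary state with $\Sigma\ne0$ and*
$$\int\rho_n\prod_{i=1}^n(1+|v_i|)\,dv_i\le C^n.\tag{1.10}$$
*Suppose that $U_{\alpha\beta}\in C_c^\infty$ whenever $\alpha$ or $\beta$ is neutral. Suppose also that each neutral species is joined to a charged one by a chain of species in which consecutive members have $U\not\equiv0$.*

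*Then, given the positions and species, all velocities are independent with densities $M_\alpha$. Moreover, the positions form a canonical Gibbs state. That is, given the configuration $\eta$ outside a ball and the number of particles of each species inside it, the inner positions have density proportional to $e^{-H(x_1,\dots,x_n|\eta)/T}$, where*
$$H(x_1,\dots,x_n|\eta)=\sum_{i<j}V_{\alpha_i\alpha_j}(x_i-x_j)+\sum_i\Phi_{\alpha_i}(x_i,\eta)\tag{1.11}$$
*and $\Phi_\alpha(\cdot,\eta)$ is the potential generated by $\eta$, defined in §6.1.*

At equilibrium the first relation in (1.9) is the Stillinger–Lovett sum rule [M]. Here it *defines* a temperature for a state which is not known to have one. Item 2 then says that Debye screening, usually derived from the Maxwell–Gibbs distribution, in fact forces it. The proof for $\rho_n$ uses (1.3) only up to order $n+5$. Thus a stationary plasma with $\Sigma\neq0$ and a non Maxwellian velocity distribution violates (1.3) at some order $n\le6$.

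The proof starts from the fact that, by (1.3), the truncated correlations are analytic in the wave vectors, while the Coulomb force has a pole on the complex cone $k\cdot k=0$. The residue of the hierarchy must vanish there. Together with charge conservation, this gives Ward Identities for the charge and the current on the cone (§3). At equilibrium, the one for the charge reduces to the multipole sum rules of [GLM, BGLM], which come from the same mismatch between the decay of forces and that of correlations.

We then insert two current identities, with wave vectors $k_1$ and $k_2$ on the cone, in the hierarchy. The interaction cancels and leaves a closed equation at $k_1+k_2$ (§4). As in Calderón's work on the inverse conductivity problem [C], such sums cover all small Fourier modes. Closing equations of motion by means of Ward Identities with anomalous terms is a technique known from one-dimensional Fermi systems [BFM].

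**Remark.** We do not classify the states with $\Sigma=0$, and we do not know whether screened stationary states of this kind exist. By (5.1), the current of each particle would have to be cancelled exactly by a backflow in its cloud. We also do not treat hard cores or slower decay of correlations. In particular, we do not prove the ergodic hypothesis for all states of finite specific entropy, which is the form needed in [OVY].

## 2. The hierarchy for the truncated correlations

### 2.1 Modes and lists

Let $N(f)=\sum_af(z_a)$. A *polynomial* is a polynomial in variables $N(f)$ with $f\in C_c^\infty$. The joint cumulant of $N(f_1),\dots,N(f_n)$ is
$$\int\prod_if_i(z_i)\,dc_n:=\sum_\pi\int u_{|\pi|}\prod_{B\in\pi}f_B(z_B)\,dz_B,\qquad f_B=\prod_{i\in B}f_i.\tag{2.1}$$
Here each block $B$ carries a single integration variable $z_B$. This formula defines translation invariant signed measures $c_n$.

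A *mode* with wave vector $k\in\mathbb C^d$ is a function $f(z)=e^{k\cdot x}\varphi(v,\alpha)$, where $\varphi$ is smooth and all its derivatives are polynomially bounded. The dot product is bilinear and $k^2=k\cdot k$. Ordinary Fourier modes have imaginary $k$.

For a list of modes $\mathbf f=(f_1,\dots,f_n)$ and $J\subset\{1,\dots,n\}$, we write $\mathbf f_J$ for the sublist and $k_J=\sum_{i\in J}k_i$. The list is *balanced* if $\sum_ik_i=0$. It is *generic* if $k_J^2\ne0$ for every nonempty proper subset $J$. Generic lists are dense among those with a given total wave vector.

For a balanced list we define
$$\langle f_1;\dots;f_n\rangle=\int_{x_1\in[0,1]^d}\prod_if_i(z_i)\,dc_n.\tag{2.2}$$
By translation invariance this is symmetric in the entries. Each statement below involves only finitely many orders $n$. We fix $\mu>0$ smaller than $\mu_0$ and than the corresponding $\mu_n$, and *all balanced lists are understood to satisfy*
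$$\sum_i|\operatorname{Re}k_i|<\mu.\tag{2.3}$$
This condition is preserved when some entries are merged and their wave vectors added. Since $\sum_ik_i\cdot x_i=\sum_ik_i\cdot(x_i-x_1)$, the bound (1.3) shows that (2.2) converges absolutely and is holomorphic in the wave vectors on the convex set (2.3). When we vary one wave vector in a balanced list, we adjust that of the last entry to keep the balance.

We shall use the free generator $L=v\cdot\nabla_x$ and the modes
$$Q_k=q_\alpha e^{k\cdot x},\qquad I_k=LQ_k=q_\alpha (k\cdot v)e^{k\cdot x},\qquad P_k=\frac{q_\alpha^2}{m_\alpha}e^{k\cdot x},\qquad \chi_{\beta,k}=\delta_{\alpha\beta}e^{k\cdot x}.\tag{2.4}$$
Thus $Q_k$ is the charge and $I_k$ the longitudinal current. We also need the operators
$$D_{\beta,k}=\frac{\delta_{\alpha\beta}}{m_\alpha}e^{k\cdot x}k\cdot\nabla_v,\qquad D_k=\sum_\beta q_\beta D_{\beta,k},\qquad \tilde D_k=\sum_\beta\frac{q_\beta^2}{m_\beta}D_{\beta,k},$$
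$$X_k=[D_k,L]=\frac{q_\alpha}{m_\alpha}e^{k\cdot x}\big[k\cdot\nabla_x-(k\cdot v)\,k\cdot\nabla_v\big].\tag{2.5}$$
The operators $D_{\beta,k}$ commute with each other. All operators act on lists by the Leibniz rule. For instance, $D_k\mathbf f$ is the formal sum $\sum_j(f_1,\dots,D_kf_j,\dots,f_n)$, and functionals of lists are extended by linearity.

Finally we introduce a cutoff. Let $\zeta$ be smooth, compactly supported and equal to $1$ near $0$. Let $G_R$ be the compactly supported radial function with $\nabla G_R=\zeta(|x|/R)\nabla G$. We write $V^R$ and $F^R$ for $V$ and $F$ with $G_R$ in place of $G$. Since $F^R$ is odd and integrable,
$$\int F^R(z,z')\rho_1(z')\,dz'=0.\tag{2.6}$$

### 2.2 The equations of motion

Put $\hat U_{\alpha\beta}(k)=\int U_{\alpha\beta}(x)e^{-k\cdot x}dx$, which is holomorphic for $|\operatorname{Re}k|<\mu_0$, and
$$W_{\alpha\beta}(k)=\frac{q_\alpha q_\beta}{k^2}-\hat U_{\alpha\beta}(k).$$
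For a balanced list $(f,\mathbf f)=(f,f_1,\dots,f_n)$, $n\geq 0$, define
$$\Gamma(f|\mathbf f)=\langle Lf;\mathbf f\rangle+K(f|\mathbf f)+\sum_{\emptyset\ne J\subset\{1,\dots,n\}}\ \sum_{\alpha,\beta}W_{\alpha\beta}(k_J)\,\langle\chi_{\beta,-k_J};\mathbf f_J\rangle\,\langle D_{\alpha,k_J}f;\mathbf f_{J^c}\rangle,\tag{2.7}$$
$$K(f|\mathbf f)=\int_{x\in[0,1]^d}\frac1{m_\alpha}F(z,z')\cdot\nabla_vf(z)\prod_{i=1}^nf_i(z_i)\;c_{n+2}(dz,dz',dz_1,\dots,dz_n).\tag{2.8}$$
The force $F$ is locally integrable and bounded at infinity, so $K$ is holomorphic on (2.3). The only singularities of $\Gamma$ are therefore the explicit poles $1/k_J^2$. One should read $\Gamma(f|\mathbf f)$ as the truncated correlation of the time derivative of $N(f)$ with the $N(f_i)$.

**Lemma 2.1.** *Let $\mathbf f$ be balanced and generic, and let $\mathbf f^j$ be $\mathbf f$ without its $j$-th entry. Then*
$$\sum_j\Gamma(f_j|\mathbf f^j)=0.\tag{2.9}$$

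The proof is a rewriting of (1.4) and is given in Appendix A.

## 3. Ward Identities

### 3.1 The identity for the charge

Let $\mathcal N=\{k\in\mathbb C^d:\ k^2=0,\ 0<2|\operatorname{Re}k|<\mu\}$. Note that $k^2=0$ means that $\operatorname{Re}k$ and $\operatorname{Im}k$ are orthogonal and of equal length.

**Lemma 3.1.** *There is a continuous odd function $\lambda$ on $\mathcal N$ such that, for all $k\in\mathcal N$ and all lists $\mathbf f$ with total wave vector $-k$,*
$$\langle Q_k;\mathbf f\rangle=\lambda(k)\langle D_k\mathbf f\rangle.\tag{3.1}$$

*Proof.* By continuity we may take $\mathbf f$ generic. Let $g=q_\alpha(\bar k\cdot v)e^{k'\cdot x}$, where $k'$ is close to $k$ and $k'^2\neq0$, and write (2.9) for the list $(g,\mathbf f)$. As $k'\to k$, a denominator vanishes only in the term $J=\mathbf f$ of $\Gamma(g|\mathbf f)$ and in the terms $J=\{g\}$ of $\Gamma(f_j|g,\mathbf f^j)$. We multiply by $k'^2$ and pass to the limit. With $k'=k$ in $g$, this gives
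$$\langle Q_k;\mathbf f\rangle\langle D_{-k}g\rangle+\langle Q_{-k};g\rangle\langle D_k\mathbf f\rangle=0.$$
Since $\langle D_{-k}g\rangle=-\omega^2|k|^2\ne0$, we obtain (3.1) with $\lambda(k)=\langle Q_{-k};g\rangle/(\omega^2|k|^2)$, which is continuous.

Now apply (3.1) at $-k$ with $\mathbf f=g$. We get $\langle Q_{-k};g\rangle=-\lambda(-k)\omega^2|k|^2$, so $\lambda$ is odd. ∎

### 3.2 Insertion of a Ward Identity in the equations of motion

A holomorphic function on $\{2|\operatorname{Re}k|<\mu\}$ which vanishes on $\mathcal N$ is divisible by $k^2$. Indeed, the quotient is holomorphic away from $0$, because $\nabla k^2\ne0$ there, and it extends to $0$ by Hartogs' theorem.

Let $g_k$ be either $Q_k$ or $I_k$. Suppose that, for some function $\tau$ and all lists $\mathbf f$,
$$\langle g_k;\mathbf f\rangle=\tau(k)\langle D_k\mathbf f\rangle,\qquad k\in\mathcal N.\tag{3.2}$$
Then $\langle g_k;\chi_{\beta,-k}\rangle=0$ on $\mathcal N$, so the function
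$$\nu(k)=\frac{\langle g_k;Q_{-k}\rangle}{k^2}\tag{3.3}$$
is holomorphic. Hence the pole in the term $J=\{g_k\}$ of $\Gamma(f|g_k,\mathbf f)$ is removable. We define that term on $\mathcal N$ by continuity.

**Lemma 3.2.** *Assume (3.2) and let $k\in\mathcal N$.*

*a) Let $(f,g_k,\mathbf f)$ be balanced, with $k_J^2\ne0$ and $(k+k_J)^2\ne0$ for every nonempty sublist $\mathbf f_J$. Then*
$$\Gamma(f|g_k,\mathbf f)=\tau(k)\big[\Gamma(D_kf|\mathbf f)+\Gamma(f|D_k\mathbf f)+\langle X_kf;\mathbf f\rangle\big]+\nu(k)\langle D_kf;\mathbf f\rangle.\tag{3.4}$$

*b) Let $\mathbf f$ be generic, with total wave vector $-k$. Then the pole of $\Gamma(g_k|\mathbf f)$ at $k^2=0$ is removable, and*
$$\Gamma(g_k|\mathbf f)=-\tau(k)\langle X_k\mathbf f\rangle-\nu(k)\langle D_k\mathbf f\rangle.\tag{3.5}$$

*Proof.* a) We treat the three terms of (2.7) in turn. By (3.2) and $D_kL=LD_k+X_k$,
$$\langle Lf;g_k;\mathbf f\rangle=\tau\big[\langle LD_kf;\mathbf f\rangle+\langle Lf;D_k\mathbf f\rangle+\langle X_kf;\mathbf f\rangle\big].$$

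For the term $K$, note that (3.2) persists when the wave vectors of the list are shifted by imaginary vectors with zero sum. Both sides are then Fourier transforms of finite measures in the relative positions of the entries, so these measures coincide. We may therefore insert in (3.2) any function of the relative positions and species which is integrable on both sides. We do so for the lists $(m_\alpha^{-1}\partial_{v^i}f,\,1,\,\mathbf f)$ and the components $F^i(z,z')$ of the force. Since $D_k$ commutes with $\nabla_v$ and $D_k1=0$, we get
$$K(f|g_k,\mathbf f)=\tau\big[K(D_kf|\mathbf f)+K(f|D_k\mathbf f)\big].$$

In the last term of (2.7) there are three kinds of subsets.

- If $J$ does not contain $g_k$, we apply (3.2) to the second bracket. Since $D_k$ commutes with $D_{\alpha,k_J}$, that bracket becomes
$$\tau\big[\langle D_{\alpha,k_J}D_kf;\mathbf f_{J^c}\rangle+\langle D_{\alpha,k_J}f;D_k\mathbf f_{J^c}\rangle\big].$$
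- If the subset is $J\cup\{g_k\}$ with $J\ne\emptyset$, we apply (3.2) to the first bracket, which becomes $\tau\langle\chi_{\beta,-k-k_J};D_k\mathbf f_J\rangle$.
- If the subset is $\{g_k\}$, the contribution of $\hat U$ vanishes on $\mathcal N$. The Coulomb contribution is $\nu(k)\langle D_kf;\mathbf f\rangle$.

The first two kinds add up to $\tau$ times the last term of (2.7) for $\Gamma(D_kf|\mathbf f)+\Gamma(f|D_k\mathbf f)$. This proves (3.4).

b) For $g_k=Q_k$ there is no pole, because $\nabla_vQ_k=0$. For $g_k=I_k$ the pole occurs only in the term $J=\mathbf f$, where it is cancelled by the factor
$$\langle D_{\alpha,-k}I_k\rangle=-k^2\bar\rho_\alpha q_\alpha/m_\alpha.\tag{3.6}$$
Hence (2.9) for the list $(g_k,\mathbf f)$ extends to $k\in\mathcal N$ by continuity.

We apply (3.4) to each $\Gamma(f_j|g_k,\mathbf f^j)$. This is allowed because $\mathbf f$ is generic and $k+k_J=-k_{J^c}$. The sum $\sum_j[\Gamma(D_kf_j|\mathbf f^j)+\Gamma(f_j|D_k\mathbf f^j)]$ vanishes, by (2.9) for the generic balanced lists which make up $D_k\mathbf f$. What remains is (3.5). ∎

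**Remark.** The term with $\nu$ is an anomaly. Although $g_k$ is uncorrelated with the charge on $\mathcal N$, it can remain correlated with the electric potential.

### 3.3 The identity for the current and the temperature

By Lemma 3.1, the assumption (3.2) holds for $g_k=Q_k$ with $\tau=\lambda$. We write the corresponding $\nu$ as $-\theta$, so that
$$\langle Q_k;Q_{-k}\rangle=-k^2\theta(k),\qquad T:=\theta(0).\tag{3.7}$$
Charge conservation reads $\Gamma(Q_k|\mathbf f)=\langle I_k;\mathbf f\rangle$. Therefore (3.5) gives
$$\langle I_k;\mathbf f\rangle=\theta(k)\langle D_k\mathbf f\rangle-\lambda(k)\langle X_k\mathbf f\rangle,\qquad k\in\mathcal N,\tag{3.8}$$
first for generic $\mathbf f$ and then, by continuity, for all $\mathbf f$.

The functions $\lambda$ and $\theta$ are fixed by the compatibility of two such identities. Given $k_1$ and $k_2$, we put $p=k_1+k_2$ and $\sigma=k_1\cdot k_2$, and we abbreviate $Q_{k_i},I_{k_i},D_{k_i},X_{k_i}$ by $Q_i,I_i,D_i,X_i$. Directly from (2.4) and (2.5),
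$$D_1I_2=D_2I_1=X_2Q_1=\sigma P_p,\qquad X_2I_1=-X_1I_2=\sigma\,(k_1-k_2)\cdot v\,P_p,\qquad [D_2,X_1]=-\sigma\tilde D_p.\tag{3.9}$$
We also put $S_P(p)=\langle P_p;P_{-p}\rangle$. By (2.1) and the Riemann–Lebesgue lemma,
$$\lim_{|\xi|\to\infty}S_P(i\xi)=\sum_\alpha\bar\rho_\alpha q_\alpha^4/m_\alpha^2>0.\tag{3.10}$$

**Lemma 3.3.** *On $\mathcal N$ one has $\lambda=0$ and $\theta=T$. Hence, for $k\in\mathcal N$,*
$$\langle Q_k;\mathbf f\rangle=0,\qquad \langle I_k;\mathbf f\rangle=T\langle D_k\mathbf f\rangle.\tag{3.11}$$

*Proof.* Fix $k\in\mathcal N$. Take $k_1=sk$ and $k_2=t\bar k$, with $s,t\in\mathbb C$, $0<|s|\le1$ and $t\ne0$ small. Then $k_1,k_2\in\mathcal N$ and $\sigma=st|k|^2\ne0$. The vector $p$ varies in the complex plane spanned by $\operatorname{Re}k$ and $\operatorname{Im}k$. By (3.10), $S_P$ does not vanish identically on this plane. So $S_P(p)\ne0$ for a dense set of $(s,t)$.

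We compute $\langle Q_1;I_2;P_{-p}\rangle$ in two ways. By (3.1) it equals $\lambda(k_1)\sigma S_P(p)$. By (3.8) it equals
$$-\lambda(k_2)\big[\sigma S_P(p)+\langle Q_1;X_2P_{-p}\rangle\big].$$
The mode $X_2P_{-p}$ does not depend on $v$, so its correlation with $Q_1$ vanishes by (3.1). By continuity, $\lambda(sk)=-\lambda(t\bar k)$ for all our $s$ and $t$. Thus $\lambda(sk)$ is independent of $s$. Since $\lambda$ is odd, it vanishes.

Next we apply (3.8), now with $\lambda=0$, to each of the two currents in $\langle I_1;I_2;P_{-p}\rangle$. This gives $\theta(k_1)\sigma S_P(p)=\theta(k_2)\sigma S_P(p)$, hence $\theta(sk)=\theta(t\bar k)$. Taking $s=1$ and $t\to0$, we find $\theta(k)=T$. ∎

## 4. The closed equation

By (3.11), Lemma 3.2 applies to $g_k=I_k$ with $\tau=T$. From now on $\nu(k)=\langle I_k;Q_{-k}\rangle/k^2$ and $\nu_i=\nu(k_i)$.

**Lemma 4.1.** *Let $k_1,k_2\in\mathcal N$ and $p=k_1+k_2$, with $p^2\ne0$. If $(I_1,I_2,\mathbf f)$ is balanced, then*
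$$T\langle LP_p;\mathbf f\rangle+(\nu_1+\nu_2)\langle P_p;\mathbf f\rangle=T^2\langle\tilde D_p\mathbf f\rangle.\tag{4.1}$$

*Proof.* By continuity we may assume that $k_J^2\ne0$ and $(k_2+k_J)^2\ne0$ for all nonempty proper sublists $\mathbf f_J$.

We let $k_1$ and $k_2$ vary near their given values and consider $\Gamma(I_1|I_2,\mathbf f)$. Only two subsets in (2.7) have a denominator which can vanish. For $\{I_2\}$ the pole is removable by (3.3), and for the whole list $(I_2,\mathbf f)$ it is removable by (3.6). So $\Gamma(I_1|I_2,\mathbf f)$ is jointly holomorphic near the given point, and we can compute it by approaching this point in two ways.

First we keep $k_1\in\mathcal N$ and take $k_2^2\ne0$. The list $(I_2,\mathbf f)$ is generic, and (3.5) gives
$$\Gamma(I_1|I_2,\mathbf f)=-T\langle X_1I_2;\mathbf f\rangle-T\langle I_2;X_1\mathbf f\rangle-\nu_1\langle D_1I_2;\mathbf f\rangle-\nu_1\langle I_2;D_1\mathbf f\rangle.$$
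We let $k_2$ return to $\mathcal N$ and use (3.11) and (3.9):
$$\Gamma(I_1|I_2,\mathbf f)=T\langle X_2I_1;\mathbf f\rangle-T^2\langle D_2X_1\mathbf f\rangle-\nu_1\sigma\langle P_p;\mathbf f\rangle-\nu_1T\langle D_2D_1\mathbf f\rangle.\tag{4.2}$$

Next we keep $k_2\in\mathcal N$ and take $k_1^2\ne0$. Then (3.4) gives
$$\Gamma(I_1|I_2,\mathbf f)=T\big[\sigma\Gamma(P_p|\mathbf f)+\Gamma(I_1|D_2\mathbf f)+\langle X_2I_1;\mathbf f\rangle\big]+\nu_2\sigma\langle P_p;\mathbf f\rangle.$$
Here $\Gamma(P_p|\mathbf f)=\langle LP_p;\mathbf f\rangle$, because $P_p$ does not depend on $v$. The lists in $D_2\mathbf f$ are generic. So, when $k_1$ returns to $\mathcal N$, we can use (3.5) for $\Gamma(I_1|D_2\mathbf f)$:
$$\Gamma(I_1|I_2,\mathbf f)=T\sigma\langle LP_p;\mathbf f\rangle-T^2\langle X_1D_2\mathbf f\rangle-T\nu_1\langle D_1D_2\mathbf f\rangle+T\langle X_2I_1;\mathbf f\rangle+\nu_2\sigma\langle P_p;\mathbf f\rangle.\tag{4.3}$$

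We subtract (4.2) from (4.3) and use $[D_1,D_2]=0$ and $[D_2,X_1]=-\sigma\tilde D_p$. Dividing by $\sigma=p^2/2\neq 0$, we get (4.1). ∎

## 5. Proof of Theorem 1.1

### 5.1 The sum rules: proof of (1.9)

By (3.7), $S(\xi)=|\xi|^2\theta(i\xi)$. Since $S\ge0$, we have $T\ge0$. The function $\theta-T$ vanishes on $\mathcal N$, so it is divisible by $k^2$. This proves the first relation.

In the second identity of (3.11), replace $k$ by $sk$ and take $\mathbf f=e^{-sk\cdot x}\varphi$. Divide by $s$ and let $s\to0$. Since $\mathcal N$ spans $\mathbb C^d$, we obtain
$$\langle q_\alpha v;\varphi\rangle=T\Big\langle\frac{q_\alpha}{m_\alpha}\nabla_v\varphi\Big\rangle.\tag{5.1}$$
Choosing for $\varphi$ the components of $q_\alpha v$ gives $\Sigma=T\omega^2\mathbb 1$.

From now on $\Sigma\ne0$, that is $T>0$.

### 5.2 The Maxwell distribution: proof of item 2

At large wave vectors, an identity like (4.1) localizes on a single particle.

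**Lemma 5.1.** *Let $\ell$ be a real unit vector, $R_j\to\infty$ and $p_j=iR_j\ell$. Let $c^j_\alpha\to c_\alpha$ and $w_j\to\ell\cdot w$ be convergent sequences of numbers. Suppose that, for all lists $\mathbf f$ with imaginary wave vectors summing to $-p_j$,*
$$\big\langle c^j_\alpha(\ell\cdot v-w_j)e^{p_j\cdot x};\mathbf f\big\rangle=T\Big\langle\Big(\frac{c^j_\alpha}{m_\alpha}e^{p_j\cdot x}\,\ell\cdot\nabla_v\Big)\mathbf f\Big\rangle.\tag{5.2}$$
*Then, for all $n$ and whenever $c_{\alpha_1}\ne0$,*
$$\ell\cdot\Big(v_1-w+\frac T{m_{\alpha_1}}\nabla_{v_1}\Big)u_n=0.\tag{5.3}$$

*Proof.* Let $[f_1,\dots,f_n]$ denote (2.2) with $u_n\,dz_1\cdots dz_n$ in place of $dc_n$. Take a balanced list $(f_1,\dots,f_n)$ with imaginary wave vectors. We apply (5.2) to $(e^{-p_j\cdot x}f_1,f_2,\dots,f_n)$ and expand both sides by (2.1). On the right side, the Leibniz rule lets the operator act on one block product $f_B$ at a time.

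If the factors $e^{p_j\cdot x}$ and $e^{-p_j\cdot x}$ belong to different blocks, the term tends to zero by the Riemann–Lebesgue lemma. If they belong to the same block, they cancel. In the limit we get
$$\sum_\pi[\mathcal Af_{B_1},f_{B_2},\dots,f_{B_{|\pi|}}]=0,\qquad \mathcal A=c_\alpha\,\ell\cdot\Big(v-w-\frac T{m_\alpha}\nabla_v\Big),$$
where $B_1$ is the block containing $1$. By induction on $n$, $[\mathcal Af_1,f_2,\dots,f_n]=0$. Uniqueness of the Fourier transform now gives (5.3) in the sense of distributions. ∎

Let $\xi\in\mathbb R^d$ with $0<|\xi|<\mu$. Choose $\xi'\perp\xi$ of the same length and put $k_{1,2}=(i\xi\pm\xi')/2$. Then $k_1,k_2\in\mathcal N$ and $p=i\xi$, so (4.1) holds for all lists with imaginary wave vectors summing to $-p$. We use its special case $\mathbf f=P_{-p}$ to eliminate $\nu_1+\nu_2$, and we divide by $T$:
$$S_P(p)\big[\langle LP_p;\mathbf f\rangle-T\langle\tilde D_p\mathbf f\rangle\big]=\langle LP_p;P_{-p}\rangle\,\langle P_p;\mathbf f\rangle.\tag{5.4}$$
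Both sides are real analytic in $\xi$ and in the other imaginary wave vectors. Hence (5.4) holds for *all* $\xi\in\mathbb R^d$.

Now take $p=iR_j\ell$ with $R_j\to\infty$ and divide by $iR_jS_P(p)$, which is nonzero for large $j$ by (3.10). We obtain (5.2) with $c^j_\alpha=c_\alpha=q_\alpha^2/m_\alpha$ and
$$w_j=\frac{\langle LP_{p_j};P_{-p_j}\rangle}{iR_jS_P(p_j)}\longrightarrow\ell\cdot w,\qquad w:=\frac{\langle c_\alpha^2v\rangle}{\langle c_\alpha^2\rangle}.$$
The limit follows again from the Riemann–Lebesgue lemma.

Call a species $\alpha$ *thermal* if (5.3) holds for all $n$ and all $\ell$ when $\alpha_1=\alpha$. This means that $u_n/M_{\alpha}(v_1)$ does not depend on $v_1$, and then the same is true for $\rho_n$. We have shown that all charged species are thermal, which proves item 2.

### 5.3 The equilibrium equations: proof of (1.7)

By translation invariance, (1.4) is unchanged when a constant is added to all velocities. So we may assume $w=0$, and we do so from now on.

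Write $\rho_n=r_n\prod_{i\text{ thermal}}M_{\alpha_i}(v_i)$, where $r_n$ does not depend on the thermal velocities. Inserting this in (1.4) gives
$$\sum_{i\text{ thermal}}v_i\cdot\Big[\nabla_{x_i}r_n-\frac1T(\mathcal F_ir)_n\Big]+\sum_{i\text{ not thermal}}\Big[v_i\cdot\nabla_{x_i}r_n+\frac1{m_{\alpha_i}}\nabla_{v_i}\cdot(\mathcal F_ir)_n\Big]=0.$$
This expression is affine in the thermal velocities, so each coefficient vanishes:
$$T\nabla_{x_i}r_n=(\mathcal F_ir)_n\qquad(i\text{ thermal}),\tag{5.5}$$
$$\sum_{i\text{ not thermal}}\Big[v_i\cdot\nabla_{x_i}r_n+\frac1{m_{\alpha_i}}\nabla_{v_i}\cdot(\mathcal F_ir)_n\Big]=0.\tag{5.6}$$
If all species are charged, (5.5) is (1.7). This completes the proof of Theorem 1.1. ∎

**Remark.** For $\rho_n$ we used (4.1) with lists of $n$ entries. Through the term $K$, this needs (3.8) for $n+2$ entries, and hence (3.1) for $n+3$ entries. The latter needs (2.9) for $n+4$ entries, which involves $c_{n+5}$. This is the count announced in §1.

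## 6. Proof of Theorem 1.2

Let $N_\Lambda$ be the number of particles in a bounded set $\Lambda$. By (1.10), $\mathbb Ee^{tN_\Lambda}<\infty$ for all $t$. We shall repeatedly use the following fact.

**(M)** *A signed measure on configurations vanishes if it annihilates all polynomials and all the functions $e^{tN_\Lambda}$ are absolutely integrable.*

Indeed, expanding the exponential shows that such a measure annihilates every $e^{iN(f)}$.

We erase the velocities of the thermal species and write the configuration as $\eta=(\eta',\eta'')$. Here $\eta'$ contains the positions and species of the thermal particles, and $\eta''$ the phase points of the others. The correlation functions of $\eta$ are the $r_n$.

### 6.1 The potential of an infinite configuration

Put $\Phi^R_\alpha(x,\eta)=\sum_{b\in\eta}V^R_{\alpha\alpha_b}(x-x_b)$. Then $\nabla\Phi_\alpha^{2R}-\nabla\Phi_\alpha^R=q_\alpha E_R$, where
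$$E_R(x)=\sum_bq_{\alpha_b}\nabla(G_{2R}-G_R)(x-x_b)$$
is a smooth centered field.

By (1.9) and the boundedness of $S$, we have $S(\xi)\le C|\xi|^2$. Hence, for $R\geq1$,
$$\mathbb E|E_R(x)|^2\le C\|\nabla^2(G_{2R}-G_R)\|_2^2\le CR^{-d}.$$
The same bound holds for each derivative of $E_R$. By Sobolev's inequality, $\mathbb E\sup_\Lambda|E_R|^2\le C_\Lambda R^{-d}$.

It follows that $\sum_j\sup_\Lambda|E_{2^j}|$ converges almost surely and in $L^2$. So, along $R=2^j$, the fields $\nabla\Phi_\alpha^R$ converge to the gradient of a function $\Phi_\alpha(\cdot,\eta)$. This function is $C^1$ away from the particles and is defined up to an additive constant. Removing finitely many particles does not affect the convergence.

### 6.2 The positions of the thermal particles

Fix thermal species $\alpha_1,\dots,\alpha_n$ and write $\underline x=(x_1,\dots,x_n)$. Let $\mathcal C(d\underline x,d\eta)$ be the reduced Campbell measure,
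$$\int\Psi\,d\mathcal C=\mathbb E\sum\Psi\big(x_{a_1},\dots,x_{a_n},\eta\setminus\{a_1,\dots,a_n\}\big),$$
where the sum runs over distinct particles of these species.

**Lemma 6.1.** *There is a $\sigma$-finite measure $\mathfrak m$ such that*
$$\mathcal C(d\underline x,d\eta)=e^{-H(\underline x|\eta)/T}\,d\underline x\;\mathfrak m(d\eta).\tag{6.1}$$

*Proof.* Under $\mathcal C$, the joint density of $\underline x$ and of $l$ distinct particles of $\eta$ is $r_{n+l}$. Let $\psi\in C_c^\infty$ and let $A(\eta)$ be a polynomial. By (2.6), the equations (5.5) say that
$$\int\big[T\nabla_{x_i}\psi-\psi\nabla_{x_i}H\big]A\,d\mathcal C=0,\tag{6.2}$$
provided the integral is computed with $V^R$ and then $R\to\infty$.

We can take this limit under the integral, even with $e^{tN_\Lambda}$ in place of $A$. For the part of the force given by $F^R$ with $R=1$, integrability follows from (1.10). For the rest, it follows from §6.1 and the Schwarz inequality. By (M), (6.2) then holds for all bounded measurable $A$.

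We disintegrate $\mathcal C$ with respect to $\eta$ and use a countable dense set of functions $\psi$. For almost every $\eta$, the conditional measure $\pi_\eta(d\underline x)$ satisfies $\nabla(e^{H/T}\pi_\eta)=0$ on the open set where the $x_i$ are distinct from each other and from the points of $\eta$. This set carries $\pi_\eta$, and it is connected because $d\ge2$. So $e^{H/T}\pi_\eta$ is a multiple of Lebesgue measure. ∎

### 6.3 The neutral species

**Lemma 6.2.** *All species are thermal.*

The idea is that displacing one thermal particle perturbs the dynamics of the others locally, and (6.1) tells us how the state responds. This replaces the stability assumption made in [AGGL].

*Proof.* Suppose not. By the hypothesis on chains, there are a thermal species $\alpha$ and a non thermal species $\beta_0$ with $U_{\alpha\beta_0}\not\equiv0$. Put $h_y(x,\beta)=U_{\alpha\beta}(x-y)$ if $\beta$ is not thermal, and $h_y(x,\beta)=0$ otherwise. Non thermal species are neutral, so $h_y$ is smooth and compactly supported in $x$. For the same reason we can choose the additive constants so that
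$$\Phi_\alpha(y,\eta)=\Phi_\alpha(y,\eta')+N(h_y).$$

Take $n=1$ and $\alpha_1=\alpha$ in §6.2. Then $\mathcal C=\bar\rho_\alpha\,dy\,\mathbb P_y(d\eta)$, where the Palm measures $\mathbb P_y$ are translates of each other. By (6.1) there is a set $Y$ of full Lebesgue measure such that, for $y,y'\in Y$,
$$\mathbb P_{y'}=g(\eta')\,e^{-N(h)/T}\,\mathbb P_y,\qquad h=h_{y'}-h_y,\tag{6.3}$$
with $0<g<\infty$ almost surely.

Let $\mathcal L_y$ generate the motion of $\eta''$ when $\eta'$ and an extra particle of species $\alpha$ at $y$ are held fixed:
$$\mathcal L_y=\sum_{a\in\eta''}\Big[v_a\cdot\nabla_{x_a}+\frac1{m_{\alpha_a}}\Big(\sum_{b\in\eta}F(z_a,z_b)-\nabla h_y(z_a)\Big)\cdot\nabla_{v_a}\Big].$$
The equations (5.6) say that, for polynomials $A(\eta'')$ and $B(\eta')$,
$$\mathbb E_y[B\,\mathcal L_yA]=0.\tag{6.4}$$
This holds first for almost every $y$, and then for all $y$ by continuity. By (M) it extends to bounded measurable $B$. It also extends to $e^{N(h)/T}A$ in place of $A$, by truncating the exponential series and cutting off large velocities. In this last step the integrands are dominated by $Ce^{CN_\Lambda}\sum_{a\in\eta'',\,x_a\in\Lambda}(1+|v_a|)$, which is integrable by (1.10).

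Define
$$\mathcal S_hA=N(Lh)A-T\sum_a\frac1{m_{\alpha_a}}\nabla h(z_a)\cdot\nabla_{v_a}A.$$
For $h=h_{y'}-h_y$ one has
$$\mathcal L_{y'}\big(e^{N(h)/T}A\big)=e^{N(h)/T}\big(\mathcal L_yA+T^{-1}\mathcal S_hA\big).$$
We write (6.4) at $y'$ for the test functions $B/g$ and $e^{N(h)/T}A$, use (6.3), and subtract (6.4) at $y$. This gives
$$\mathbb E_y[B\,\mathcal S_hA]=0,\tag{6.5}$$
first for bounded $B$ supported where $g>\varepsilon$, and then for all bounded $B$. Since $\mathcal S_h$ is linear in $h$, (6.5) also holds for $h=h_{y'}-h_{y''}$, with any $y,y',y''\in Y$.

This $h$ does not depend on $y$, so we can remove the conditioning. Let $N_{\alpha,\Lambda}$ count the particles of species $\alpha$ in a ball $\Lambda$. We replace $B$ by $B(\eta'\cup\{y\})/(1+N_{\alpha,\Lambda}(\eta'))$ and integrate over $y\in\Lambda$:
$$\mathbb E\big[\mathbb 1(N_{\alpha,\Lambda}\ge1)\,B\,\mathcal S_hA\big]=0.$$
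Since $\operatorname{Var}N_{\alpha,\Lambda}=O(|\Lambda|)$, the indicator tends to $1$ in probability as $\Lambda\uparrow\mathbb R^d$. Hence $\mathbb E[B\,\mathcal S_hA]=0$ for bounded $B$, and by dominated convergence for polynomial $B$.

We now let $y''\to\infty$. The contribution of $h_{y''}$ tends to zero, by (1.3) and because $\mathbb EN(Lh_{y''})=0$. We then restore the Maxwellian factors of the thermal particles. The result is that $\mathbb E[\mathcal S_{h_y}A]=0$ for every polynomial $A$ in the full configuration, for $y\in Y$ and, by continuity, for all $y$.

By the Leibniz rule, the same identity holds for cumulants. Taking Fourier transforms as in Appendix A, we obtain (5.2) for every $p_j=iR_j\ell$, with
$$w_j=0,\qquad c^j_\beta=\hat U_{\alpha\beta}(p_j)\,\mathbb 1(\beta\text{ not thermal}).$$

The function $\hat U_{\alpha\beta_0}$ is analytic and not identically zero. So for almost every $\ell$ we can choose $R_j\to\infty$ with $c^j\ne0$. We normalize the vectors $c^j$ and pass to a subsequence which converges to some $c\ne0$. By Lemma 5.1, some non thermal species satisfies (5.3) in the direction $\ell$.

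There are finitely many species, so one of them satisfies (5.3) for a set of directions of positive measure. Such a set spans $\mathbb R^d$. This species is therefore thermal, a contradiction. ∎

We can now conclude. By Lemma 6.2, (1.6) holds for all species. The state has the same correlation functions as the one obtained by attaching independent Maxwellian velocities to its positions, and by (M) the two coincide.

Finally, restrict (6.1) to the set where all the $x_i$ lie in a ball $\Lambda$ and $\eta$ has no particle in $\Lambda$. Up to a combinatorial factor, this restriction is the joint law of the inner positions and of the outer configuration, on the event that the particles in $\Lambda$ have exactly the species $\alpha_1,\dots,\alpha_n$. This gives the conditional density $e^{-H/T}$ with $H$ as in (1.11), and proves Theorem 1.2. ∎

## Appendix A. Proof of Lemma 2.1

Let $\mathcal L^R$ be the derivation on polynomials defined by
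$$\mathcal L^RN(f)=N(Lf)+\sum_{a,b}\frac1{m_{\alpha_a}}F^R(z_a,z_b)\cdot\nabla_vf(z_a).$$
Every polynomial is a linear combination of sums $\sum f_1(z_{a_1})\cdots f_n(z_{a_n})$ over distinct particles. By (2.6), the subtraction in (1.5) has no effect when $F$ is replaced by $F^R$. By (1.3) and dominated convergence, (1.4) therefore says that $\mathbb E[\mathcal L^RA]\to0$ as $R\to\infty$, for every polynomial $A$.

Let $\kappa$ denote the joint cumulant. By the Leibniz rule,
$$\sum_j\kappa\big(N(f_1),\dots,\mathcal L^RN(f_j),\dots,N(f_n)\big)$$
is a sum of products of moments, each containing a factor of the form $\mathbb E[\mathcal L^RA]$. So it also tends to zero.

To the double sum in $\mathcal L^RN(f_j)$ we apply the product formula
$$\kappa(ZZ',Z_1,\dots,Z_l)=\kappa(Z,Z',Z_1,\dots,Z_l)+\sum_{J\subset\{1,\dots,l\}}\kappa(Z,Z_{J^c})\,\kappa(Z',Z_J).$$
The term $J=\emptyset$ vanishes by (2.6). In the other terms we can let $R\to\infty$, by (1.3). We obtain
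$$\begin{aligned}\sum_j\Big\{&\int Lf_j(z_j)\prod_{i\ne j}f_i(z_i)\,dc_n\\&+\int\frac{F(z_j,z')\cdot\nabla_vf_j(z_j)}{m_{\alpha_j}}\prod_{i\ne j}f_i(z_i)\Big[c_{n+1}(dz_1,\dots,dz_n,dz')+\sum_{\emptyset\ne J\not\ni j}c_{n-|J|}(dz_{J^c})\,c_{|J|+1}(dz_J,dz')\Big]\Big\}=0.\end{aligned}\tag{A.1}$$

By dominated convergence, (A.1) extends to $f_i=\psi_i(x)\varphi_i(v,\alpha)$, with $\psi_i$ a Schwartz function and $\varphi_i$ as in §2.1. We take $\psi_i(x)=\int\hat\psi_i(\xi_i)e^{k_i\cdot x}d\xi_i$, where $k_i=i\xi_i$. We choose the $\hat\psi_i$ smooth and supported close to the wave vectors of a generic balanced list. Let $\tilde f_i=e^{k_i\cdot x}\varphi_i$. By translation invariance,
$$\int\prod_if_i\,dc_n=(2\pi)^d\int\delta\Big(\sum_i\xi_i\Big)\langle\tilde f_1;\dots;\tilde f_n\rangle\prod_i\hat\psi_i(\xi_i)\,d\xi_i.$$
A similar formula expresses the term with $c_{n+1}$ through $K$.

In the remaining terms we first integrate $\prod_{i\in J}f_i\;c_{|J|+1}(dz_J,dz')$ over $z_J$ and $v'$. For $z'$ of species $\beta$, this gives the following density in $x'$:
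$$\int e^{k_J\cdot x'}\langle\chi_{\beta,-k_J};\tilde{\mathbf f}_J\rangle\prod_{i\in J}\hat\psi_i(\xi_i)\,d\xi_i.$$
It is a Schwartz function whose Fourier transform vanishes near the origin. Convolution with the force $-\nabla V_{\alpha\beta}$ multiplies $e^{k_J\cdot x}$ by $k_JW_{\alpha\beta}(k_J)$. This produces the last term of (2.7).

Since the $\hat\psi_i$ are arbitrary, (2.9) holds for generic balanced lists with imaginary wave vectors. After multiplication by the product of the $k_J^2$ over the nonempty proper subsets, its left side is holomorphic on the convex set (2.3). It vanishes for imaginary wave vectors, hence identically. ∎

## References

[AGGL] M. Aizenman, G. Gallavotti, S. Goldstein, J. L. Lebowitz, *Stability and equilibrium states of infinite classical systems*, Commun. Math. Phys. 48 (1976), 1–14.

[BFM] G. Benfatto, P. Falco, V. Mastropietro, *Universality of one-dimensional Fermi systems, II. The Luttinger liquid structure*, Commun. Math. Phys. 330 (2014), 217–282.

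[BGLM] L. Blum, Ch. Gruber, J. L. Lebowitz, Ph. A. Martin, *Perfect screening for charged systems*, Phys. Rev. Lett. 48 (1982), 1769–1772.

[BF] D. C. Brydges, P. Federbush, *Debye screening*, Commun. Math. Phys. 73 (1980), 197–246.

[C] A. P. Calderón, *On an inverse boundary value problem*, in Seminar on Numerical Analysis and its Applications to Continuum Physics, Rio de Janeiro (1980), 65–73.

[FFL] J. Fritz, T. Funaki, J. L. Lebowitz, *Stationary states of random Hamiltonian systems*, Probab. Theory Relat. Fields 99 (1994), 211–236.

[GV] G. Gallavotti, E. Verboven, *On the classical KMS boundary condition*, Nuovo Cimento B 28 (1975), 274–286.

[GeS] G. Genovese, S. Simonella, *On the stationary BBGKY hierarchy for equilibrium states*, J. Stat. Phys. 148 (2012), 89–112.

[GLM] Ch. Gruber, J. L. Lebowitz, Ph. A. Martin, *Sum rules for inhomogeneous Coulomb systems*, J. Chem. Phys. 75 (1981), 944–954.

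[G] B. M. Gurevich, *Gibbs random fields invariant under infinite-particle Hamiltonian dynamics*, Theoret. and Math. Phys. 90 (1992), 289–312.

[GS] B. M. Gurevich, Yu. M. Suhov, *Stationary solutions of the Bogoliubov hierarchy equations in classical statistical mechanics, 1–4*, Commun. Math. Phys. 49 (1976), 63–96; 54 (1977), 81–96; 56 (1977), 225–236; 84 (1982), 333–376.

[I] J. Z. Imbrie, *Debye screening for jellium and other Coulomb systems*, Commun. Math. Phys. 87 (1983), 515–565.

[J] B. Jancovici, *Exact results for the two-dimensional one-component plasma*, Phys. Rev. Lett. 46 (1981), 386–388.

[LO] C. Liverani, S. Olla, *Ergodicity in infinite Hamiltonian systems with conservative noise*, Probab. Theory Relat. Fields 106 (1996), 401–445.

[M] Ph. A. Martin, *Sum rules in charged fluids*, Rev. Mod. Phys. 60 (1988), 1075–1127.

[OVY] S. Olla, S. R. S. Varadhan, H.-T. Yau, *Hydrodynamical limit for a Hamiltonian system with weak noise*, Commun. Math. Phys. 155 (1993), 523–560.

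[S] H. Spohn, *Large Scale Dynamics of Interacting Particles*, Springer, 1991.

[VW] J. J. L. Velázquez, R. Winter, *The two-particle correlation function for systems with long-range interactions*, arXiv:1803.01163.
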